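\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{esint}
\usepackage[paper=a4paper,textwidth=6.15in,textheight=8.65in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
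\title[An $L^1$ bound for the curvature tensor]{An $L^1$ bound for the full curvature tensor on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that lower bounds on Ricci curvature and volume control the $L^1$ norm of the full Riemann tensor on a K\"ahler unit ball. The Riemannian analogue is false in every dimension $n\ge4$, even for metrics $C^1$-close to the round sphere. The proof has two main parts. A closed positive $(1,1)$-form is close to rank one, with a power gain, at most points where it is large. In a codimension two neck, the curvature away from the axis is controlled linearly by the entropy pinching.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The purpose of this paper is to control the whole curvature tensor of a noncollapsed K\"ahler manifold by a lower bound on its Ricci curvature. No polarization and no upper curvature bound is assumed.

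\begin{theorem}\label{thm:main}
Let $(M^n,g,J)$ be a complete K\"ahler manifold with $n=2m\ge4$. If $\Ric\ge-(n-1)g$ and $\Vol(B_1(p))\ge v>0$, then
\[
\int_{B_1(p)}|\Rm|\,dV\le C(n,v).
\]
\end{theorem}

Smoothings of the product of $\mathbb C^{m-1}$ with a two-dimensional cone show that the exponent cannot be raised. The K\"ahler condition cannot be dropped.

\begin{theorem}\label{thm:counter}
For every $n\ge4$ there are metrics $g_i$ on $S^n$ with $\Ric_{g_i}\ge(n-1)g_i$ which converge in $C^1$ to the unit round metric and satisfy $\int_{S^n}|\Rm_{g_i}|\,dV_{g_i}\to\infty$.
\end{theorem}

Petrunin \cite{Pet} bounded the local integral of scalar curvature under a lower sectional curvature bound. In that setting the scalar curvature dominates $|\Rm|$ pointwise, up to a constant. Under a two-sided Ricci bound and noncollapsing, Cheeger and Naber \cite{CN} bounded $\Rm$ in $L^q$ for $q<2$, and Jiang and Naber \cite{JN} reached $q=2$. Under a lower Ricci bound alone, Yau's conjecture and its noncollapsed form \cite[Conjecture~2.18]{Nab} concern the scalar curvature, or equivalently $|\Ric|$. The collapsed form is false \cite{HZ,Xu}.

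In the K\"ahler case, Liu and Sz\'ekelyhidi \cite{LS} bounded $\int|\Ric|$ on almost Euclidean balls and on noncollapsed polarized manifolds. The closest earlier result is due to Jiang and Liu \cite{JL}, who obtained $\int_{B_1(p)}|\Ric|\le C(n,v)$ under the hypotheses of Theorem~\ref{thm:main}. The passage from $\Ric$ to $\Rm$ is not formal. At the linear level $\Rm$ is a singular integral of $\Ric$, and singular integrals are unbounded on $L^1$. Theorem~\ref{thm:counter} shows that positivity of $\Ric$ does not remove this obstruction. It is a geometric form of Ornstein's non-inequality \cite{Orn}, and we derive it from a theorem of Kirchheim and Kristensen \cite{KK}.

What removes the obstruction in the K\"ahler case is that the Ricci form is both positive and closed. Such a form can concentrate only in rank one. Qualitatively this belongs with the theorems of Alberti \cite{Alb} and De Philippis and Rindler \cite{DR}. We prove a version with a power gain, using the Chern--Levine--Nirenberg inequality. Where $\Ric$ has rank one, it determines the single large component of $\Rm$ algebraically, and we show that the other components have higher integrability. This gives Proposition~\ref{prop:chart}, a linear estimate on almost Euclidean balls.

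To pass to general balls we use the neck decomposition of Cheeger, Jiang and Naber \cite{CJN}, with the summation scheme of \cite{JN,JL}. There is a second difficulty here. On a regular ball in a neck, part of the curvature is produced by the singular axis, and the known estimates bound it only by the square root of the entropy pinching. That bound is not summable. Proposition~\ref{prop:decay} replaces it by a linear bound plus a geometrically decaying term.

Section~\ref{sec:background} collects the results quoted from \cite{CJN,JL,LS} and some elementary lemmas. Sections~\ref{sec:chart} and~\ref{sec:neck} prove the two estimates, and Section~\ref{sec:proof} combines them. Theorem~\ref{thm:counter} is proved in Section~\ref{sec:counter}.

\section{Hessian estimates, charts, and neck regions}\label{sec:background}

We write $\Ric\ge-\kappa g$ and $\RR=\Ric+\kappa g$, and put
\[
e(f)=|\Hess f|^2+\RR(\nabla f,\nabla\bar f),
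\]
summed over components if $f$ is vector-valued. Constants in $\lesssim$ depend only on $n$ on almost Euclidean balls, and on $n,v,\eta$ in a neck. The symbol $\Psi$ denotes a quantity that tends to zero with the smallness parameter in force.

\subsection{A Calder\'on--Zygmund lemma}

All balls below are noncollapsed and satisfy $\kappa r^2\lesssim1$. We use freely the Sobolev--Poincar\'e inequality, the Cheng--Yau gradient estimate, the cutoff functions of \cite{CC96}, and the bounds $Cd^{2-n}$ and $Cd^{1-n}$ for a Dirichlet Green's function and its interior gradient. In particular, a function $F$ on $B_r$ is the sum of a harmonic function and a Dirichlet potential whose $L^1$ norm is at most $Cr^2\|\Delta F\|_{L^1}$. Bochner's formula gives, for any constant $c$,
\begin{equation}\label{eq:bochner}
\fint_{B_r}e(F)\lesssim\fint_{B_{2r}}|\Delta F|^2+r^{-4}\Big(\fint_{B_{2r}}|F-c|\Big)^2.
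\end{equation}
Part (a) of the next lemma is known; see \cite{CCT}. We also need the localized form (b).

\begin{lemma}\label{lem:CZ}
Let $F$ be smooth and vector-valued on $B_4$, and let $\|F\|_{L^1}+\|\Delta F\|_{L^1}\le a$.
\begin{enumerate}
\item[(a)] $\Vol\{y\in B_1:|\Hess F|>s\}\lesssim a/s$ for all $s>0$.
\item[(b)] If $t\ge Ca$, there are balls $B_i$ and a function $H\ge0$ with
\[
\sum_i\Vol(B_i)\lesssim a/t,\qquad \fint_{8B_i}|\Delta F|\lesssim t,\qquad \int H^2\lesssim ta,
\]
such that $|\Hess F|\le H$ a.e.\ on $B_1\setminus\bigcup B_i$. For each $i$, each $s>0$ and each linear functional $\xi$ of norm at most one,
\[
\Vol\{y\in B_i:|\Hess \xi F|>H+s\}\lesssim s^{-1}\int_{8B_i}|\Delta \xi F|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|\nabla F\|_{L^1(B_3)}\lesssim a$, we may multiply $F$ by a cutoff equal to one on $B_2$ and supported in $B_3$. Let $\Omega$ be the set where the maximal function of $|\Delta F|$ exceeds $t$, so that $\Vol(\Omega)\lesssim a/t$. Take a Whitney covering of $\Omega$ by balls $B_i$ whose radii $r_i$ are $1/100$ of the distance from the center to $\Omega^c$. Take a partition of unity $\chi_i$ supported in $2B_i$ with $r_i|\nabla\chi_i|+r_i^2|\Delta\chi_i|\lesssim1$.

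Let $p_i$ be the Dirichlet solution of $\Delta p_i=\Delta F$ on $8B_i$. For neighboring balls, $p_j-p_i$ is harmonic on $3B_i$ with $L^1$ average $O(tr_i^2)$. Hence $q_i=\sum_j\chi_j(p_j-p_i)$ satisfies $|q_i|\lesssim tr_i^2$ and $|\Delta q_i|\lesssim t$ on $2B_i$.

The series $\sum\chi_jp_j$ and its Laplacian converge in $L^1$. It follows that $\tilde F=F-\sum\chi_jp_j$ has compact support, $|\Delta\tilde F|\lesssim t$ and $\|\Delta\tilde F\|_{L^1}\lesssim a$. By Bochner's formula,
\[
H=|\Hess\tilde F|+\sum_i1_{B_i}|\Hess q_i|
\]
satisfies $\int H^2\lesssim ta$. Off $\Omega$ we have $F=\tilde F$, so the Hessians agree a.e.\ there. Taking $t=s$ proves (a), which is trivial for $s\le Ca$. On $B_i$ we have $F=\tilde F+q_i+p_i$. Keep the balls that meet $B_1$, and apply (a) to $\xi p_i$ at scale $r_i$. This proves (b).
\end{proof}

\subsection{Holomorphic charts}

For holomorphic functions $z=(z^1,\dots,z^m)$ let $G=(\langle dz^a,dz^b\rangle)$, normalized to be $I$ on $\mathbb C^m$. If $z$ is a coordinate system, write $\omega=\frac i2g_{a\bar b}\,dz^a\wedge d\bar z^b$ and $\Box=g^{a\bar b}\partial_a\partial_{\bar b}=\Delta/4$. Euclidean balls, volume and norms carry an index $0$, and $|g|_0$ is the norm of the matrix $(g_{a\bar b})$. Put
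\[
\varphi=\log\det G,\qquad \varrho=\ddb\varphi+\kappa\omega.
\]
Then $dV=e^{-\varphi}dV_0$, the scalar curvature is $S=\Delta\varphi$, and $\varrho$ is closed and nonnegative. For holomorphic $f,f'$ we have, up to normalizing constants,
\begin{equation}\label{eq:gramcurv}
\partial_a\partial_{\bar b}\langle df,df'\rangle=\langle\nabla_adf,\nabla_bdf'\rangle+\Rm(\partial_a,\partial_{\bar b},df,\overline{df'}).
\end{equation}
Taking the trace gives
\begin{equation}\label{eq:CS}
|\Delta\langle df,df'\rangle|\lesssim e(f)^{1/2}e(f')^{1/2}+\kappa|df||df'|.
\end{equation}

Recall that a harmonic map to $\mathbb R^k$ is an $\eps$-splitting map on $B_s$ if its components have gradient at most $1+\eps$, its Gram matrix is $\eps$-close to $I$ in $L^1$ average, and $s^2\fint|\Hess|^2\le\eps^2$.

\begin{definition}
A holomorphic map $z$ with $z(p)=0$ is an \emph{$\eps$-chart of scale $1$ at $p$} if $\kappa\le\eps^3$, the ball $B_{1/\eps}(p)$ is $\eps$-close to a Euclidean ball in the Gromov--Hausdorff sense, and $z$ is an $\eps$-splitting map on $B_s(p)$ for $1\le s\le1/\eps$. Other scales are defined by rescaling.
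\end{definition}

\begin{theorem}\label{thm:charts}
\textup{(a) \cite[Theorem 1.4]{LS}} Given $\eps$, there is $\delta(n,\eps)>0$ such that, if $\kappa\le\delta^3$ and $B_{1/\delta}(p)$ is $\delta$-close to a Euclidean ball, then there is an $\eps$-chart of scale $1$ at $p$.

\textup{(b) \cite[Theorems 7.2 and 7.10]{CJN}} Fix $K$. For small $\eps$, an $\eps$-chart $z$ of scale $1$ is a diffeomorphism from $B_K(p)$ onto its image and a $\Psi$-Gromov--Hausdorff approximation there. For $x\in B_{10}(p)$ and $0<r\le10$, put $T_{x,r}=(\fint_{B_r(x)}G)^{-1/2}$. Then $T_{x,r}(z-z(x))$ is a $\Psi$-chart of scale $r$ at $x$, and $T_{x,r}T_{x,2r}^{-1}$ and its inverse have operator norm at most $1+\Psi$.
\end{theorem}

The metric may degenerate in these coordinates, but only mildly. The next lemma lets us move Euclidean estimates to $g$.

\begin{lemma}\label{lem:weights}
Fix $K$ and $N$. For an $\eps$-chart of scale $1$ with $\eps$ small, the following hold.
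\begin{enumerate}
\item[(a)] On $B^0_K$ we have $G\lesssim I$, $|g|_0\lesssim e^{-\varphi}$ and $\int e^{-N\varphi}dV_0\lesssim1$.
\item[(b)] Let $q=2n/(n+1)$. Every closed real $(1,1)$-form $\alpha$ on $B_8$ equals $\ddb f$ on $B_2$, where $\|\nabla f\|_{L^2(B_2)}\lesssim\|\alpha\|_{L^q(B_8)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Euclidean $\partial\bar\partial$-lemma: a closed $(1,1)$-form has an interior potential that is controlled in $L^1$ by its mass, and in $W^{2,s}$ by its $L^s$ norm for $1<s<\infty$. To see this, subtract $\ddb$ of the Newton potential of the trace. The remainder has harmonic coefficients.

The first two bounds in (a) follow from the gradient bound for $z$. Thus $\omega$ has bounded Euclidean mass, and $\omega=\ddb u$ with $u$ bounded in $L^1$ and bounded above. As $\eps\to0$, the plurisubharmonic functions $\varphi+\kappa u$ are bounded above and tend to zero in measure, hence in $L^1_{\rm loc}$. Hartogs' lemma and H\"ormander's integrability theorem \cite[Theorem~4.4.5]{Hor} bound $\int e^{-N(\varphi+\kappa u)}$, which gives (a).

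For (b), choose $2n/(n+2)<s<q$. By (a) and H\"older's inequality, the Euclidean $L^s$ norm of $\alpha$ is at most $C\|\alpha\|_{L^q}$. So $df$ is controlled in the Euclidean $L^{ns/(n-s)}$ norm, and this exponent exceeds $2$. Apply (a) and H\"older's inequality again.
\end{proof}

We also need a fact from linear algebra.

\begin{lemma}\label{lem:algebra}
Let $R$ be an algebraic K\"ahler curvature tensor, let $\Pi$ be a real hyperplane, and put $W=\Pi\cap J\Pi$. Then
\[
|R|\lesssim|\Ric(R)|+\big|R|_\Pi\big|,\qquad |R|\lesssim|\Ric(R)|+\sup_{a\in W,\ |a|=1}|R(\cdot,\cdot,\cdot,a)|.
\]
\end{lemma}

\begin{proof}
By unitary invariance it suffices to show that $R=0$ when either right side vanishes. Write $\Pi=W\oplus\mathbb Re$, with $e$ a unit vector orthogonal to $W$. In both cases $R(Y,a,Y',a')=0$ for $a,a'\in W$ and all $Y,Y'$. In the first case this uses $R(Je,a,\cdot,\cdot)=-R(e,Ja,\cdot,\cdot)$. Since the Ricci form vanishes, $R(e,Je,\cdot,\cdot)=-\sum_cR(c,Jc,\cdot,\cdot)$, summed over a unitary basis of $W$. This gives first $R(e,Je,Y',a')=0$ and then $R(e,Je,e,Je)=0$.
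\end{proof}

\subsection{Neck regions}

An $(n-2,\delta_0,\eta)$-neck is a set $\N=B_{2R}(q)\setminus\bigcup_{x\in\C}\overline B_{r_x}(x)$, with $q\in\C$, satisfying the axioms in \cite{CJN}; see also \cite[Definition~2.2]{JL}. We use the following ones directly. First, $\kappa R^2\lesssim\delta_0^2$. Second, if $x\in\C$ and $r_x\le s\le R/\delta_0$, then $B_s(x)$ is $\delta_0^2s$-close to the vertex ball of a cone splitting off $\mathbb R^{n-2}$, and is not $\eta s$-close to that of a cone splitting off $\mathbb R^{n-1}$. Third, the axis of this cone lies within $s/100$ of $\C$ when $B_{2s}(x)\subset B_{2R}(q)$. The packing measure is $\mu=\sum_{x\in\C}r_x^{n-2}\delta_x$.

\begin{theorem}[\cite{CJN}]\label{thm:necks}
Suppose $\Ric\ge-(n-1)g$, $\Vol(B_1(p))\ge v$, $\eta>0$ and $\delta_0\le\delta_0(n,v,\eta)$. Then $B_1(p)$ is covered by sets $\N_a\cap B_{r_a}(x_a)$ and balls $B_{r_b}(x_b)$, with $r_a,r_b\le1$ and
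\[
\sum r_a^{n-2}+\sum r_b^{n-2}\le C(n,v,\delta_0,\eta).
\]
Each $\N_a\subset B_{2r_a}(x_a)$ is an $(n-2,\delta_0,\eta)$-neck. Each $B_{2r_b}(x_b)$ is $4\eta r_b$-close to the vertex ball of a cone splitting off $\mathbb R^{n-1}$. In every such neck,
\begin{equation}\label{eq:ahlfors}
s^{n-2}\lesssim\mu(B_s(x))\lesssim s^{n-2}\qquad(x\in\C,\ s\ge r_x,\ B_{2s}(x)\subset B_{2R}(q)).
\end{equation}
\end{theorem}

Put $k=n-2$. As $\delta_0\to0$, the manifolds rescaled about $x\in\C$ by any $r\in[r_x,R]$ subconverge to a cone
\[
X_\beta=\mathbb R^k\times C(S^1_{2\pi\beta}),\qquad \beta_0\le\beta\le1-\beta_0,\qquad \beta_0=\beta_0(n,v,\eta)>0.
\]
We write $o$ for the vertex, $y\in\mathbb R^k$ for the coordinates along the axis, and $\rho$ for the distance to the axis. A point of $\N\cap B_R(q)$ at distance $d$ from $\C$ stays a distance comparable to $d$ from the axis. By Theorem~\ref{thm:charts}(a), for given $\eps$ and small $\delta_0$, it carries an $\eps$-chart of scale $c_0d$, where $c_0=c_0(n,v,\eta,\eps)$; see \cite[Corollary~2.15]{JL}.

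We shall use that locally bounded harmonic functions subconverge locally uniformly and in $H^1$, and that harmonic functions on the limit are, on smaller balls, such limits \cite{AH}.

\subsection{Frames}

Fix a large constant $\Lambda=\Lambda(n,v,\eta)$.

\begin{definition}
Let $x\in\C$, and rescale so that $r=1$. A \emph{frame} on $B_r(x)$ is a map $f=(u^1,\dots,u^k,b)$ with
\[
\Delta u^a=0,\qquad \Delta b=2n,\qquad u(x)=0,\qquad |\nabla u|+|\nabla b|\le\Lambda.
\]
Its \emph{Gram errors} $\mathcal G=(A,L,P)$ and its energy density are
\begin{gather*}
A^{ab}=\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab},\qquad L^a=\langle\nabla b,\nabla u^a\rangle-2u^a,\qquad P=|\nabla b|^2-4b,\\
e_f=e(u)+|\Hess b-2g|^2+\RR(\nabla b,\nabla b).
\end{gather*}
With $\kappa$ the rescaled Ricci bound, set
\[
D(f)=\kappa+\fint_{B_1}(e_f+|\mathcal G|^2),\qquad E(f)=\kappa+\fint_{B_1}(e_f+|\mathcal G|).
\]
Let $D(x,r)$ and $E(x,r)$ be the infima over all frames on $B_r(x)$.
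\end{definition}

The distinction between $|\mathcal G|^2$ and $|\mathcal G|$ is the square-root loss mentioned in the introduction. Bochner's formula gives
\begin{equation}\label{eq:framebochner}
|\Delta\mathcal G|\lesssim e_f+\kappa.
\end{equation}
If $E(f)\le1$, then $\mathcal G$ is bounded, so $D(f)\lesssim E(f)$. Approximating the model frame $(y,|y|^2+\rho^2)$ shows that $E(x,r)\le\Psi(\delta_0)$ for $r_x\le r\le R$. Conversely, since $\beta<1$, frames with $D(f)\to0$ subconverge to the model frame up to a rotation of $y$. The condition $u(x)=0$ can always be restored by the substitution
\begin{equation}\label{eq:recenter}
(u,b)\mapsto(u-c,\ b-2c\cdot u+|c|^2),
\end{equation}
which changes $(A,L,P)$ to $(A,\ L-2Ac,\ P-4c\cdot L+4c\cdot Ac)$.

The sharp cone-splitting and Poisson estimates of \cite{CJN} bound $D$ by the drop of the localized entropy $\W_t$. Up to \eqref{eq:recenter} and fixed changes of scale, the next statement is \cite[Theorem~2.7, Remark~2.8 and Corollary~2.12]{JL}. When its right side is not small, it is trivial.

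\begin{theorem}\label{thm:frames}
For $\Lambda$ large and $\delta_0$ small, there is a function $\W_t(x)$, nonincreasing in $t$ and with values in $[-C(n,v),0]$, with the following property. If $x\in\C\cap B_{R+r}(q)$ and $\Lambda r_x\le r\le R/\Lambda^2$, then
\[
D(x,r)\lesssim\frac{r^2}{R^2}+r^{2-n}\int_{\C\cap B_{\Lambda r}(x)}\big(\W_{r^2/\Lambda^2}-\W_{\Lambda^2r^2}\big)\,d\mu.
\]
\end{theorem}

The last quoted result says that the axis is complex, with a linear error.

\begin{lemma}[{\cite[Lemma 2.16]{JL}}]\label{lem:pairing}
Let $M$ be K\"ahler and $\delta_0$ small. Let $f$ be a frame on $B_r(x)$ with $D(f)$ small, $r\ge256r_x$ and $B_{2r}(x)\subset B_{2R}(q)$. After a constant rotation of $u$,
\[
\fint_{B_{r/8}(x)}\sum_{j=1}^{m-1}|J\nabla u^{2j-1}-\nabla u^{2j}|^2\lesssim D(f).
\]
\end{lemma}

\section{The curvature estimate in a chart}\label{sec:chart}

Throughout this section $z$ is an $\eps$-chart of scale $1$ at $p$, with $\eps=\eps(n)$ small, $K=1000$, and
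\begin{equation}\label{eq:a}
\kappa+\int_{B_K}e(z)\le a\le1.
\end{equation}
By Bochner's formula, every such chart satisfies \eqref{eq:a} with $a=1$.

\begin{proposition}\label{prop:chart}
We have $\int_{B_1}|\Rm|\lesssim1$. Moreover, for every measurable set $Z$ with $\Vol(Z)\le a$,
\begin{equation}\label{eq:chart}
\int_{B_1}|\Rm|\lesssim a+\Big(\int_{B_K\setminus Z}|\Rm|^{1/2}\Big)^2.
\end{equation}
\end{proposition}

\noindent\textit{Idea of the proof.}
By \eqref{eq:gramcurv}, the curvature is essentially $\ddb G$, and $\Delta G$ has mass $O(a)$. Lemma~\ref{lem:CZ}(a) therefore shows that, apart from a harmonic contribution, $|\Rm|>a\lambda$ only on a set of volume $O(1/\lambda)$. We need to gain a power of $\lambda$.

Lemma~\ref{lem:rankone} shows that outside a set of measure $O(\lambda^{-1.1})$ there is a complex hyperplane along which all averages of $\varrho$ are $O(a\lambda^{0.9})$. Lemma~\ref{lem:transfer} transfers this to the energies $e(w)$ of $m-1$ linear functions $w$. The corresponding rows of $\Delta G$ are then smaller than the whole matrix by a power of $\lambda$. Lemma~\ref{lem:CZ}(b) turns this into a gain for the corresponding components of $\Rm$, and the remaining component is given by $\Ric$. We have not tried to optimize the exponents.

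\subsection{Closed positive forms}

We first bound the mass of $\varrho$.

\begin{lemma}\label{lem:mass}
$\int_{B_{500}}|\Ric|\,dV+\int_{B^0_{400}}\tr_0\varrho\,dV_0\lesssim a$.
\end{lemma}

\begin{proof}
Let $\bar G$ be the average of $G$ on $B_K$. Then
\[
\varphi=\log\det\bar G+\tr\big(\bar G^{-1}(G-\bar G)\big)+O\big(|G-\bar G|^2(1+|\varphi|)\big).
\]
Since $|\nabla G|^2\lesssim e(z)$, the Sobolev inequality and Lemma~\ref{lem:weights}(a) bound the integral of the error by $Ca$. Testing $S=\Delta\varphi$ against a cutoff and using \eqref{eq:CS} gives $\int_{B_{500}}(S+n\kappa)\lesssim a$. Finally, $|g|_0\lesssim e^{-\varphi}$ gives $\tr_0\varrho\,dV_0\lesssim(S+n\kappa)\,dV$.
\end{proof}

The next lemma is purely Euclidean. Its proof uses a partial Legendre transform in the radius of mollification, in the spirit of Kiselman \cite{Kis}, to select a stopping scale at each point without losing plurisubharmonicity.

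\begin{lemma}\label{lem:rankone}
Let $\varrho$ be a smooth closed nonnegative $(1,1)$-form on $B^0_{400}$ of mass at most $a$, and let $\lambda\ge\lambda_0(n)$. Outside a subset of $B^0_3$ of measure $O(\lambda^{-1.1})$, each $y\in B^0_3$ has a complex hyperplane $W_y$ such that, for all $0<r\le100$,
\begin{equation}\label{eq:rankone}
\fint_{B^0_r(y)}\tr_0\varrho\lesssim a\lambda^{1.1},\qquad \fint_{B^0_r(y)}\tr_0(\varrho|_{W_y})\lesssim a\lambda^{0.9}.
\end{equation}
\end{lemma}

\begin{proof}
Assume $a=1$, and write $\varrho=\ddb\psi$ on $B^0_{300}$ with $\|\psi\|_{L^1}\lesssim1$. On $B_{10}^0$ we have $\psi\lesssim1$ and $\int e^{-c\psi}\lesssim1$. Lelong's monotonicity gives
\begin{equation}\label{eq:lelong}
r^2\fint_{B^0_r(x)}\Delta_0\psi\lesssim1\qquad(x\in B^0_5,\ r\le200).
\end{equation}
Let $\psi_r$ be the convolution of $\psi$ with the normalized kernel $cr^{-n}(1-|x|^2/r^2)_+^4$, and let $\psi_0=\psi$. Integration by parts gives
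\begin{equation}\label{eq:dr}
\partial_r\psi_r(x)=c'r^{1-n}\int\Delta_0\psi(x+x')\,(1-|x'|^2/r^2)^5_+\,dx'.
\end{equation}
Put $t=\lambda^{0.9}$ and
\[
\Phi(x)=\max_{0\le r\le1}\big(\psi_r(x)-tr^2\big),\qquad x\in B^0_5.
\]
Choose a maximizer $r(x)$. By \eqref{eq:lelong} and \eqref{eq:dr}, $r(x)\lesssim t^{-1/2}$.

For $r(x)\le r\le1/4$ we have $\psi_{4r}-\psi_{2r}\le\psi_{4r}-\psi_{r(x)}\le16tr^2$ at $x$. With \eqref{eq:dr}, and \eqref{eq:lelong} for larger radii, this gives
\begin{equation}\label{eq:above}
\fint_{B^0_r(x)}\Delta_0\psi\lesssim t\qquad(r(x)\le r\le200).
\end{equation}
Let $M(x)$ be the complex Hessian of $\psi_r$ at $x$, evaluated at $r=r(x)$. If $r(x)>0$, then $\partial_r\psi_r(x)=2tr$ there, and \eqref{eq:dr} gives $\tr M(x)\gtrsim t$.

The function $\Phi$ is plurisubharmonic and semiconvex. Wherever it is twice differentiable, $(\Phi_{a\bar b})\ge M(x)$, because $\psi_{r(x)}-tr(x)^2$ touches it from below. Take $\ell=C\log\lambda$ so that $\{\psi\le-\ell\}\cap B^0_5$ has measure $O(\lambda^{-2})$, and note that $\Phi\ge\psi$. Apply the Chern--Levine--Nirenberg inequality \cite{Dem} to mollifications of $\max(\Phi,-\ell)$, and then Fatou's lemma. We obtain
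\[
\int_{B^0_3\cap\{\Phi>-\ell\}}\sigma_2(\Phi_{a\bar b})\,dV_0\lesssim\log^2\lambda,
\]
where $\sigma_2$ is the second elementary symmetric function of the eigenvalues. Discarding a set of measure $O(\lambda^{-1.2})$, we may assume $\sigma_2(M(x))\le\lambda^{1.25}$. If $r(x)>0$, the second largest eigenvalue of $M(x)$ is then $O(\lambda^{0.35})$. So there is a hyperplane $W(x)$ with
\[
\fint_{B^0_{r(x)/2}(x)}\tr_0(\varrho|_{W(x)})\lesssim\lambda^{0.35}.
\]

Cover the remaining points with $r(x)>0$ by balls $B^0_{r_i/8}(x_i)$, where $r_i=r(x_i)$ and the balls $B^0_{r_i/40}(x_i)$ are disjoint. These lie in the set where the maximal function of $\Delta_0\psi$ exceeds $ct$, so $\sum r_i^n\lesssim1/t$. From $B^0_{r_i/8}(x_i)$ discard the points where the maximal function of $1_{B^0_{r_i/2}(x_i)}\tr_0(\varrho|_{W(x_i)})$ exceeds $t$. This removes measure $O(\lambda^{0.35}t^{-2})=O(\lambda^{-1.45})$ in total.

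For a surviving $y$ in this ball take $W_y=W(x_i)$. The second bound in \eqref{eq:rankone} holds for $r\le r_i/4$ by construction, and for larger $r$ by \eqref{eq:above} at $x_i$. If $r(y)=0$, any hyperplane works by \eqref{eq:above}. Finally, discard the set where the maximal function of $\Delta_0\psi$ exceeds $\lambda^{1.1}$.
\end{proof}

\subsection{From the Ricci form to Hessian energy}

The direct Bochner formula for a coordinate vector field $V$ involves $\int\Ric(V,\bar V)\,dV$. This is not controlled by the Euclidean mass of $\varrho$, since $e^{-\varphi}$ is unbounded. The following inequality avoids that integral.

\begin{lemma}\label{lem:flux}
Let $\zeta$ be an $\eps'$-chart of scale $1$, with $\eps'$ small. Let $w$ be a linear function of $\zeta$, put $F=(\langle d\zeta^a,dw\rangle)_a$, and let $V\in\mathbb C^m$. In these coordinates,
\begin{equation}\label{eq:flux}
\int_{B_1}e(w)\lesssim\int_{B_2}|F-V|_0^2\,dV+\kappa|w|_0^2+\Big(\int_{B^0_{10}}\varrho(V,\bar V)\,dV_0\Big)^{0.95}\Big(|V|_0^2\int_{B^0_{10}}\tr_0\varrho\,dV_0\Big)^{0.05}.
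\end{equation}
Also,
\begin{equation}\label{eq:gradF}
\int_{B_2}|\nabla F|^2\lesssim\int_{B_4}\big(e(w)+|F-V|_0^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a Euclidean cutoff equal to one on $B^0_{5/4}$ and supported in $B^0_{7/4}$. Regard $F^a=g^{a\bar b}\overline{w_b}$ as a vector field. It is divergence free, and $\bar F^b\nabla_{\bar b}F^a=g^{a\bar c}\partial_{\bar c}|dw|^2$. Integrating by parts,
\[
\int\chi_{a\bar b}V^a\bar F^b\,dV=0,\qquad \int\chi_{a\bar b}F^a\bar F^b\,dV=\int\chi\,\Box|dw|^2\,dV.
\]
Therefore
\[
\int\chi\,\Box|dw|^2\,dV=\int\chi_{a\bar b}(F-V)^a\overline{(F-V)^b}\,dV-\int\chi_{a\bar b}V^a\bar V^b\,e^{-\varphi}dV_0.
\]
By Bochner's formula, it remains to bound the last term from above. By homogeneity and a unitary change, take $V=\partial_1$, and write $\zeta=(\zeta^1,\zeta')$.

On the disc $\{|\zeta^1|<2\}\times\{\zeta'\}$, let $\pi\le0$ be the Green potential with $\pi_{1\bar1}=\varrho_{1\bar1}$, and let $\nu(\zeta')$ be the mass of $\varrho_{1\bar1}$. Then $\varphi-\pi$ is superharmonic on the disc, so $e^{\pi-\varphi}$ is subharmonic and $\int\chi_{1\bar1}e^{\pi-\varphi}\ge0$. Since $0\le e^{-\varphi}-e^{\pi-\varphi}\le e^{-\varphi}|\pi|$, Lemma~\ref{lem:weights}(a) gives
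\[
-\int\chi_{1\bar1}e^{-\varphi}dV_0\lesssim\|e^{-\varphi}\|_{L^{40}}\|\pi\|_{L^{40/39}}\lesssim\|\nu\|_{L^{40/39}}\le\|\nu\|_{L^1}^{0.95}\|\nu\|_{L^2}^{0.05}.
\]
Write $\varrho=\ddb\psi$ with $\|\psi\|_{L^1}$ bounded by the mass of $\varrho$. As $\psi$ is plurisubharmonic, its interior $L^2$ norm obeys the same bound. Testing $\psi_{1\bar1}$ against a cutoff on each disc shows that $\|\nu\|_{L^2}\lesssim\|\psi\|_{L^2}$. This proves \eqref{eq:flux}.

For \eqref{eq:gradF}, note that $|\bar\partial F|\lesssim|\Hess w|$. For each component, $|\partial F|^2-|\bar\partial F|^2$ is a constant multiple of $i\,dF\wedge d\bar F\wedge\omega^{m-1}/\omega^m$. Multiply by the square of a cutoff and apply Stokes' theorem to $F-V$.
\end{proof}

Fix $\lambda\ge\lambda_0(n)$. Call $y\in B_2$ \emph{good} if \eqref{eq:rankone} holds at $z(y)$ and $\fint_{B_r(y)}e(z)\le\lambda^{1.1}$ for all $r\le1$. By Lemmas~\ref{lem:mass}, \ref{lem:rankone} and~\ref{lem:weights}(a),
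\begin{equation}\label{eq:bad}
\Vol\{y\in B_2:y\text{ is not good}\}\lesssim\lambda^{-1.05}.
\end{equation}

\begin{lemma}\label{lem:transfer}
If $y$ is good, then $|g(y)|_0\lesssim\lambda^\Psi$. There is an $(m-1)$-dimensional space of linear functions $w$ of $z$ such that
\[
\fint_{B_r(y)}e(w)\lesssim a\lambda^{0.94}|w|_0^2\qquad(0<r\le1).
\]
\end{lemma}

\begin{proof}
Put $r_j=2^{-j}$, $B^j=B_{r_j}(y)$ and $T_j=T_{y,r_j}$. Let $2^J\le\lambda<2^{J+1}$, and write $\hat\jmath=\min(j,J)$.

\emph{The normalizing matrices.} For $j\ge J$, the Poincar\'e inequality shows that the averages of $G$ on $B^j$ and $B^{j+1}$ differ by $O(r_j\lambda^{0.55})$. All these averages, and $G(y)$, are therefore within $O(\lambda^{-0.45})$ of the average on $B^J$. That average is at least $c\lambda^{-\Psi}I$ by Theorem~\ref{thm:charts}(b). Hence
\begin{equation}\label{eq:T}
|T_j^{-1}|\lesssim1,\qquad|T_j|+|g(y)|_0\lesssim\lambda^\Psi,\qquad|T_jT_i^{-1}|\lesssim2^{\Psi|\hat\imath-\hat\jmath|}.
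\end{equation}
The quantities $I_j=r_j^2\fint_{B^j}e(T_jz)$ satisfy
\begin{equation}\label{eq:I}
I_j\le\Psi,\qquad \sum_{j\ge J}I_j^{1/2}\lesssim\lambda^{-0.4}.
\end{equation}

\emph{Two inequalities.} For a unit vector $V\in W_y$, let $w$ be the linear function for which $F=\langle dz,dw\rangle$ equals $V$ at $y$. Then $1\lesssim|w|_0\lesssim\lambda^\Psi$, and the multiples of these $w$ form a space of dimension $m-1$. Define
\[
X_j^2=\fint_{B^j}\big(e(w)+r_j^{-2}|T_j(F-V)|^2\big),\qquad Y_j=r_j^{-1}\fint_{B^j}|T_j(F-V)|.
\]
The sequence $X_j$ is bounded, since $F$ is smooth and $F(y)=V$.

Apply Lemma~\ref{lem:flux} at scale $r_j$, in the chart $T_j(z-z(y))$, to the vector $T_jV$. By \eqref{eq:T}, the coordinate ball in that lemma lies in a $z$-ball of radius $Cr_j$ and fills a fraction at least $c\lambda^{-\Psi}$ of it. By \eqref{eq:rankone}, the last two terms of \eqref{eq:flux} are $O(r_j^2a\lambda^{0.91+\Psi})$. The Sobolev inequality gives
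\[
\|F-V\|_{L^2}\le\tau\|\nabla F\|_{L^2}+C_\tau\|F-V\|_{L^1}
\]
at unit scale, for every $\tau>0$. Combining this with \eqref{eq:flux} and \eqref{eq:gradF}, and fixing $\tau$ small, we get
\begin{equation}\label{eq:X}
X_j\le\tfrac12X_{j-2}+C\big(Y_{j-2}+a^{1/2}\lambda^{0.46}\big)\qquad(j\ge2).
\end{equation}
For $j=0,1$, the Poincar\'e inequality and \eqref{eq:a} give $X_j\lesssim Y_j+a^{1/2}\lambda^\Psi$.

Next write $F$ on $B_2(y)$ as a harmonic function plus a potential. The harmonic part has gradient $O(a^{1/2}\lambda^\Psi)$ on $B_1(y)$. Let $\Gamma$ be the Green's function of $B_2(y)$. For $r\le1$ and $d=d(y,x')$,
\[
\fint_{B_r(y)}|\Gamma(x,x')-\Gamma(y,x')|\,dx\lesssim\min(d^{2-n},rd^{1-n}).
\]
By \eqref{eq:CS}, $r_i\fint_{B^i}|T_i\Delta F|\lesssim I_i^{1/2}X_i+\kappa r_i\lambda^\Psi$. Summing over dyadic shells gives
\begin{equation}\label{eq:Y}
Y_j\lesssim a^{1/2}\lambda^\Psi+\sum_{i\ge0}\min(1,2^{j-i})\,2^{\Psi|\hat\imath-\hat\jmath|}\,I_i^{1/2}X_i.
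\end{equation}

\emph{Absorption.} Let $X=\sup_j2^{-\hat\jmath/100}X_j$. In \eqref{eq:Y}, the terms with $i\le\hat\jmath$ and those with $i>j$ are summed geometrically, using $I_i\le\Psi$. The terms with $J\le i\le j$ are summed by the second bound in \eqref{eq:I}. Thus
\[
2^{-\hat\jmath/100}Y_j\lesssim a^{1/2}\lambda^\Psi+(\Psi+\lambda^{-0.4})X.
\]
For $\eps$ small and $\lambda_0$ large, \eqref{eq:X} now gives $X\lesssim a^{1/2}\lambda^{0.46}$. Hence $X_j^2\lesssim a\lambda^{0.94}$ for all $j$.
\end{proof}

\subsection{Completion of the estimate}

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
On $B_{100}$ write $G=G'+G''$, with $G'$ harmonic and $G''$ the Dirichlet potential. Then $\|G''\|_{L^1}+\|\Delta G''\|_{L^1}\lesssim a$. Put $\Theta=\ddb G'$. By \eqref{eq:bochner}, $\|\Theta\|_{L^2(B_{10})}\lesssim1$. We claim that for $\lambda\ge\lambda_0$,
\begin{equation}\label{eq:level}
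\Vol\big\{x\in B_1:|\Rm|>C\big(|\Ric|+|g|_0|\Theta|+a\lambda\big)\big\}\lesssim\lambda^{-1.01}.
\end{equation}

Apply Lemma~\ref{lem:CZ}(b) to $G''$ with $t=a\lambda^{0.98}$, and put $s=a\lambda^{0.995}$. Discard the points that are not good, those with $H>s$, and those with $e(z)>a\lambda^{1.01}$. Together they have volume $O(\lambda^{-1.01})$.

At almost every remaining point outside $\bigcup B_i$ we have $|\Hess G''|\le s$. Since $\Delta\tr G$ controls $e(z)$ up to $C\kappa$, also $e(z)\lesssim s$. Then \eqref{eq:gramcurv} gives $|\Rm|\lesssim|g|_0(|\Theta|+s)$.

Suppose that $B_i$ contains a good point. Lemma~\ref{lem:transfer} at that point gives orthonormal linear functions $w^2,\dots,w^m$ with $\fint_{8B_i}e(w^j)\lesssim a\lambda^{0.94}$. We also have $\fint_{8B_i}e(z)\lesssim t$. By \eqref{eq:CS},
\[
\fint_{8B_i}|\Delta\langle dz^b,dw^j\rangle|\lesssim a\lambda^{0.96}.
\]
Discard from $B_i$ the points where the corresponding entries of $\Hess G''$ exceed $H+s$, and those where some $e(w^j)$ exceeds $a\lambda^{0.97}$. This removes volume $O(\lambda^{-0.03}\Vol(B_i))$, hence $O(\lambda^{-1.01})$ in total. At the surviving points $|\Hess z||\Hess w^j|\lesssim a\lambda^{0.99}$, so \eqref{eq:gramcurv} gives
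\[
|\Rm(\cdot,\cdot,dz^b,\overline{dw^j})|\lesssim|\Theta|+s.
\]
Passing to unit covectors costs a factor $|g|_0$. By Lemma~\ref{lem:algebra}, $|\Rm|\lesssim|\Ric|+|g|_0(|\Theta|+s)$. Since $|g|_0\lesssim\lambda^\Psi$ at good points, \eqref{eq:level} follows.

Integrate \eqref{eq:level} in $\lambda$, and use Lemmas~\ref{lem:mass} and~\ref{lem:weights}(a). This gives
\begin{equation}\label{eq:almost}
\int_{B_1}|\Rm|\lesssim a+\|\Theta\|_{L^2(B_1)},
\end{equation}
which proves the first assertion.

It remains to estimate $\Theta$. The real and imaginary parts of its entries are closed trace-free $(1,1)$-forms. On any ball $B_{8r}(x)\subset B_{10}$, apply Lemma~\ref{lem:weights}(b) in the normalized chart of scale $r$. The resulting potentials are harmonic, so \eqref{eq:bochner} gives
\[
\Big(\fint_{B_r(x)}|\Theta|^2\Big)^{1/2}\lesssim\Big(\fint_{B_{8r}(x)}|\Theta|^q\Big)^{1/q},\qquad q=\frac{2n}{n+1}<2.
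\]
A reverse H\"older inequality valid on all interior balls self-improves to every smaller positive exponent on the right, by interpolation and absorption \cite{IN}. Thus $\|\Theta\|_{L^2(B_1)}\lesssim\|\Theta\|_{L^{1/2}(B_{10})}$.

By \eqref{eq:gramcurv}, $|\Theta|\lesssim|\Rm|+e(z)+|\Hess G''|$. The last two terms have $L^{1/2}$ quasinorm $O(a)$, by \eqref{eq:a} and Lemma~\ref{lem:CZ}(a). On $Z$ we use instead
\[
\|\Theta\|_{L^{1/2}(Z\cap B_{10})}\le\Vol(Z)^{3/2}\|\Theta\|_{L^2(B_{10})}\lesssim a.
\]
Inserting these bounds in \eqref{eq:almost} proves \eqref{eq:chart}.
\end{proof}

\section{The curvature on regular balls of a neck}\label{sec:neck}

We first compare $E$ with $D$, and then bound the curvature by $E$.

\subsection{Linear decay of the Gram errors}

The following proposition does not use the K\"ahler condition.

\begin{proposition}\label{prop:decay}
There are $\theta\in(0,1/100)$ and $C$, depending on $n,v,\eta$, such that for $\delta_0$ small, $x\in\C$ and $r_x\le r\le R$,
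\begin{equation}\label{eq:decay}
E(x,\theta r)\le\tfrac12E(x,r)+CD(x,r).
\end{equation}
\end{proposition}

\begin{proof}
The number $\theta$ is chosen at the end, in terms of $n$, $v$ and $\beta_0$. Suppose that \eqref{eq:decay} fails along a sequence with $\delta_0\to0$ and $C\to\infty$. Rescale so that $r=1$ and pass to a limit $X_\beta$. Frames with small errors converge to the model frame. By the gradient estimate their restrictions to $B_\theta$ are again frames, so $E(x,\theta)\le C_\theta E(x,1)$. Hence $E(x,1)>0$ and $D(x,1)=o(E(x,1))$.

Choose frames $f=(u,b)$ and $\tilde f=(\tilde u,\tilde b)$ with $E:=E(f)\le2E(x,1)$ and $D(\tilde f)=o(E)$. We may assume that $f$ converges to the model frame.

Let $\mathsf e=y\cdot\partial_y+\rho\,\partial_\rho$ be the Euler field of $X_\beta$. If the model frame is perturbed by harmonic functions $(h^1,\dots,h^k,\ell)$, the linearized Gram errors are
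\begin{equation}\label{eq:lin}
\dot A^{ab}=\partial_ah^b+\partial_bh^a,\qquad \dot L^a=\partial_a\ell+2(\mathsf e-1)h^a,\qquad \dot P=4(\mathsf e-1)\ell.
\end{equation}
By separation of variables, a harmonic function near $o$ is a sum of homogeneous ones. Their degrees are $j+l/\beta$, with integers $j,l\ge0$, where $l$ is the angular frequency. Those with $l\ge1$ vanish on the axis. Since $\beta<1$, those of degree one are the linear functions of $y$.

\emph{Step 1: $\int_{B_{1/2}}e_f=o(E)$.}
Rotate $\tilde u$ to minimize $\|u-\tilde u\|_{H^1(B_1)}$. Put $\sigma=\max(\|f-\tilde f\|_{H^1(B_1)},E^{1/2})$, so that $\sigma\to0$. The harmonic functions $(f-\tilde f)/\sigma$ are bounded in $H^1(B_1)$, and their Hessians are bounded in $L^2(B_1)$. By the Sobolev inequality on balls, no $H^1$ norm is lost at the boundary. So they subconverge strongly in $H^1(B_1)$ to some $(h,\ell)$, with $h(o)=0$.

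The Gram errors of both frames are $o(\sigma)$ in $L^1$, so the three expressions in \eqref{eq:lin} vanish. The third shows that $\ell$ is linear in $y$. The second, evaluated at $o$, gives $\ell=0$, and then shows that $h$ is linear. The first shows that $h$ is an infinitesimal rotation, and this is zero by our choice of $\tilde u$. Hence $\|f-\tilde f\|_{H^1}=o(\sigma)$, which means $\|f-\tilde f\|_{H^1}=o(E^{1/2})$. The claim follows from \eqref{eq:bochner} and $D(\tilde f)=o(E)$.

By \eqref{eq:framebochner}, $\|\Delta\mathcal G\|_{L^1(B_{1/2})}=o(E)$. Therefore $\mathcal G/E$ subconverges in $L^1(B_{1/4})$ to a harmonic triple $(\hat A,\hat L,\hat P)$ whose $L^1$ norm is $O(1)$.

\emph{Step 2: a constraint on the axis.}
Put $s=b-|u|^2$. Then $\Delta s=4-2\tr A$, and
\begin{equation}\label{eq:primes}
\begin{aligned}
L'&:=\langle\nabla s,\nabla u\rangle=L-2Au,\\
P'&:=|\nabla s|^2-4s=P-4u\cdot L+4u\cdot Au.
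\end{aligned}
\end{equation}
Let $T(u,s)$ be smooth with small compact support. Integrating $\operatorname{div}(T\nabla u^a)$ and $\operatorname{div}(T\nabla s)$ gives
\begin{gather*}
\int\big(T_a+T_bA^{ab}+T_sL'^a\big)=0,\\
\int\big(4(sT)_s+T_sP'+T_bL'^b-2T\tr A\big)=0.
\end{gather*}
Use $T=4(sU)_s$ in the first identity and $T=U_a$ in the second, and subtract. The terms without Gram errors cancel, leaving
\[
\int\Big(4(sU)_{sb}A^{ab}+4(sU)_{ss}L'^a-U_{ab}L'^b-U_{as}P'+2U_a\tr A\Big)=0.
\]
Divide by $E$ and pass to the limit. On $X_\beta$ we have $s=\rho^2$, and the volume pushes forward to a multiple of $dy\,ds$ on $\{s\ge0\}$.

Take $U=\chi(y)\psi(s/\tau)$ with $\psi(0)=1$, and let $\tau\to0$. Only the second and fourth terms survive. They give $\int(-4\chi\hat L'^a+\chi_a\hat P')\,dy=0$ on the axis, that is, $4\hat L'^a+\partial_a\hat P'=0$. By \eqref{eq:primes} this reads
\begin{equation}\label{eq:constraint}
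\partial_a\hat P=4y^b\partial_a\hat L^b-4y^by^c\partial_a\hat A^{bc}\qquad\text{on the axis}.
\end{equation}

\emph{Step 3: removing the low-order terms.}
Put $\gamma=\min(1,1/\beta-1)\ge\beta_0$ and $d=d(o,\cdot)$. The list of degrees gives
\begin{gather*}
\hat A=A_0+O(d^\gamma),\qquad \hat L=L_0+L_1+O(d^{1+\gamma}),\\
\hat P=P_0+P_1+P_2+P_*+O(d^{2+\gamma}).
\end{gather*}
A numerical subscript denotes the component of that degree with $l=0$, and $P_*$ is the component with $(j,l)=(0,1)$. The constants do not depend on $\theta$.

At order zero, \eqref{eq:constraint} gives $P_1=0$. At order one it gives $\partial_aP_2=4y^b\partial_aL_1^b$. So the matrix $\partial_aL_1^b$ is symmetric, and $\partial_aP_2=4L_1^a$. Define the harmonic functions
\[
h=-\tfrac12A_0y+\tfrac12L_0,\qquad \ell=\frac{P_0-P_2}{4}-\frac{P_*}{4(1/\beta-1)}.
\]
By \eqref{eq:lin}, their linearized Gram errors are $-A_0$, $-L_0-L_1$ and $-P_0-P_2-P_*$.

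Approximate $(h,\ell)$ by harmonic functions $(h',\ell')$ on the manifolds, and let $f'=f+E(h',\ell')$. Recenter $f'$ by \eqref{eq:recenter}. Here $c=O(E)$, so the Gram errors change by $O(E^2)$. Then $f'$ is a frame on $B_\theta(x)$. By Step~1 and \eqref{eq:bochner}, its energy there is $o(E)$. Rescaling divides $L$ by $\theta$ and $P$ by $\theta^2$, so its rescaled Gram errors have average at most $(C\theta^\gamma+o(1))E$. Thus
\[
E(x,\theta)\le(C\theta^{\beta_0}+o(1))E(x,1).
\]
This is a contradiction once $C\theta^{\beta_0}<1/2$.
\end{proof}

\subsection{From frames to curvature}

We return to K\"ahler manifolds.

\begin{proposition}\label{prop:regular}
There is $c_1=c_1(n,v,\eta)>0$ such that the following holds for $\delta_0$ small. Let $y\in\N\cap B_R(q)$ and $d=d(y,\C)$. Let $x\in\C$ satisfy $d(x,y)\le2d$, and let $1000d\le r\le\min(1000d/\theta,R/10)$. Then
\[
\int_{B_{c_1d}(y)}|\Rm|\lesssim r^{n-2}E(x,r).
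\]
\end{proposition}

\begin{proof}
Rescale so that $r=1$, so that $d\gtrsim1$. Take a frame $f$ on $B_1(x)$ with $E:=E(f)\le\Psi(\delta_0)$. It suffices to bound the integral by $CE$. Let $B$ be a ball about $y$ whose radius is a small fixed multiple of $d$, inside a chart of scale $c_0d$. On $B$, the function $s=b-|u|^2$ is bounded above and below by positive constants. Below, $B$ is shrunk by a fixed factor finitely many times.

\emph{A chart of small energy.}
Since $y\in\N$, we have $r_x<2d$, so Lemma~\ref{lem:pairing} applies. Together with \eqref{eq:primes}, it shows that the $n$ vectors
\[
\nabla u^a,\qquad \nabla s/(2\sqrt s),\qquad J\nabla s/(2\sqrt s)
\]
have Gram matrix $I+O(E^{1/2})$ in $L^2(B)$. The sum of the squares of the dual $1$-forms is therefore $g+O(E^{1/2})$. As in \cite[Section~3]{JL}, it follows that
\[
\Hess s=\frac{ds\otimes ds+(ds\circ J)\otimes(ds\circ J)}{2s}+O(E^{1/2})
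\]
in $L^2(B)$. Taking the $(1,1)$ and $(2,0)$ parts,
\begin{equation}\label{eq:logs}
\|\ddb\log s\|_{L^2}+\|\nabla\partial\log s+\partial\log s\otimes\partial\log s\|_{L^2}\lesssim E^{1/2}.
\end{equation}

Apply Lemma~\ref{lem:weights}(b) and \eqref{eq:bochner} to $\ddb$ of each of the functions $u^1,u^3,\dots,u^{n-3},\log s$. The $j$th of these becomes $2\operatorname{Re}\psi_j+f_j$, where $\psi_j$ is holomorphic and
\[
\int_B\big(f_j^2+|\nabla f_j|^2+e(f_j)\big)\lesssim E.
\]
On a smaller ball, $\operatorname{Re}\psi_j$ and $d\psi_j$ are bounded. Put $z^j=\psi_j$ for $j<m$ and $z^m=e^{\psi_m}$. Then $\nabla dz^m=z^m(\nabla d\psi_m+d\psi_m\otimes d\psi_m)$. By \eqref{eq:logs} and the Ricci terms in $e_f$, we get $\int_Be(z)\lesssim E$.

As $E\to0$, the Gram matrix of $z$ tends in $L^1$ to a fixed positive diagonal matrix. For the last entry this uses that $|z^m|^2-s\to0$. After a constant affine change, $z$ is therefore an $\eps(n)$-chart of scale $c_1d$ at $y$, with $c_1$ small and fixed. It satisfies \eqref{eq:a} with $a=CE$.

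\emph{The curvature in $L^{1/2}$.}
Write the frame as $(f^1,\dots,f^{n-1})$. Put $H^i=\Hess f^i-\lambda_ig$, where $\lambda_i=0$ for the functions $u^a$ and $\lambda_i=2$ for $b$. Let $\mathcal G^{ij}$ be the Gram error of the pair $f^i,f^j$, and let lower indices denote evaluation on the gradients $\nabla f^i$. Then $d\mathcal G^{ij}=H^i(\nabla f^j,\cdot)+H^j(\nabla f^i,\cdot)$. Consequently
\[
2H^i_{jl}=\nabla_j\mathcal G^{il}+\nabla_l\mathcal G^{ij}-\nabla_i\mathcal G^{jl},
\]
and
\[
(\Hess\mathcal G^{ij})_{ab}=\nabla_aH^i_{bj}+\nabla_aH^j_{bi}+O(|\nabla\mathcal G|+e_f).
\]
Form the combination
\[
(\Hess\mathcal G^{ij})_{hl}+(\Hess\mathcal G^{hl})_{ij}-(\Hess\mathcal G^{il})_{hj}-(\Hess\mathcal G^{hj})_{il}.
\]
The third derivatives of $f^i$ and $f^h$ cancel. By the Ricci identity, those of $f^j$ and $f^l$ add up to $\pm2\Rm_{hilj}$. Hence
\[
|\Rm_{hilj}|\lesssim|\Hess\mathcal G|+|\nabla\mathcal G|+e_f.
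\]

Let $Z=\{|\mathcal G|>c\}\cap B$, with $c$ small and fixed. Then $\Vol(Z)\lesssim E$. On $B\setminus Z$ the vectors $\nabla f^i$ form a uniformly nondegenerate basis of a real hyperplane. There $|\Ric|\lesssim e_f+\kappa$, because $\RR$ is nonnegative and $J$-invariant. By Lemma~\ref{lem:algebra},
\[
|\Rm|\lesssim|\Hess\mathcal G|+|\nabla\mathcal G|+e_f+\kappa\qquad\text{on }B\setminus Z.
\]
By \eqref{eq:framebochner}, $\|\mathcal G\|_{L^1}+\|\Delta\mathcal G\|_{L^1}\lesssim E$. Lemma~\ref{lem:CZ}(a) now gives $\|\Rm\|_{L^{1/2}(B\setminus Z)}\lesssim E$, and Proposition~\ref{prop:chart} completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

With a linear estimate on regular balls available, we can sum as in \cite{JN,JL}.

\begin{proposition}\label{prop:neck}
For $\delta_0\le\delta_0(n,v,\eta)$, each neck in Theorem~\ref{thm:necks} on a K\"ahler manifold satisfies
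\[
\int_{\N\cap B_R(q)}|\Rm|\lesssim R^{n-2}.
\]
\end{proposition}

\begin{proof}
Put $s_j=\theta^jR/\Lambda^2$. For $x\in\C$, let $\mathcal J(x)$ be the set of $j\ge0$ with $s_j\ge r_x$ and $x\in B_{R+s_j}(q)$. This is an initial segment of the nonnegative integers.

Only boundedly many $j\in\mathcal J(x)$ have $s_j<\Lambda r_x$, and for these $D(x,s_j)\lesssim1$. For the others use Theorem~\ref{thm:frames}. Fubini's theorem, \eqref{eq:ahlfors} and the monotonicity of $\W_t$ give
\[
\int_\C\sum_{j\in\mathcal J(x)}D(x,s_j)\,d\mu(x)\lesssim\int_{\C\cap B_{3R/2}(q)}\Big(1+\sum_j\big(\W_{s_j^2/\Lambda^2}-\W_{\Lambda^2s_j^2}\big)\Big)d\mu\lesssim R^{n-2}.
\]
Iterating Proposition~\ref{prop:decay} gives $\sum_{\mathcal J(x)}E(x,s_j)\lesssim1+\sum_{\mathcal J(x)}D(x,s_j)$. Hence
\begin{equation}\label{eq:sum}
\int_\C\sum_{j\in\mathcal J(x)}E(x,s_j)\,d\mu(x)\lesssim R^{n-2}.
\end{equation}

The points $y\in\N\cap B_R(q)$ with $d(y,\C)>s_0/1000$ are covered by boundedly many charts of scale comparable to $R$. By the first assertion of Proposition~\ref{prop:chart}, they contribute $O(R^{n-2})$.

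Cover the other points by balls $B_{c_1d_i}(y_i)$, where $d_i=d(y_i,\C)$ and the concentric balls of one fifth the radius are disjoint. Let $x_i\in\C$ be nearest to $y_i$, and choose $j(i)$ with $1000d_i\le s_{j(i)}<1000d_i/\theta$. For every $x\in\C\cap B_{d_i}(x_i)$ we have $j(i)\in\mathcal J(x)$, and Proposition~\ref{prop:regular} applies. Since $d_i\ge r_{x_i}$, averaging with \eqref{eq:ahlfors} gives
\[
\int_{B_{c_1d_i}(y_i)}|\Rm|\lesssim\int_{\C\cap B_{d_i}(x_i)}E(x,s_{j(i)})\,d\mu(x).
\]
By volume comparison, each pair $(x,j)$ occurs for boundedly many $i$. Sum over $i$ and use \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Noncollapsed limits have no singularities of codimension one \cite{CC97}. So for $\eta=\eta(n,v)$ small, each ball $B_{r_b}(x_b)$ in Theorem~\ref{thm:necks} is covered by boundedly many balls carrying $\eps(n)$-charts of scale comparable to $r_b$. Proposition~\ref{prop:chart} bounds its curvature integral by $Cr_b^{n-2}$. Now fix $\delta_0=\delta_0(n,v,\eta)$ as in Proposition~\ref{prop:neck}. Then
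\[
\int_{B_1(p)}|\Rm|\le C\Big(\sum_ar_a^{n-2}+\sum_br_b^{n-2}\Big)\le C(n,v).\qedhere
\]
\end{proof}

\section{The Riemannian case}\label{sec:counter}

A Riemannian metric can concentrate curvature along a hypersurface with Ricci tensor of full rank. This is the behavior that Lemma~\ref{lem:rankone} excludes for K\"ahler metrics, and we now use it to prove Theorem~\ref{thm:counter}. The use of laminates to produce $L^1$ counterexamples goes back to Conti, Faraco and Maggi \cite{CFM}.

\begin{theorem}[{\cite[Theorem 1.1]{KK}}]\label{thm:KK}
Let $\mathcal K$ be an open convex cone in a finite-dimensional space, and let $\mathcal D$ be a spanning cone of directions. Let $F:\mathcal K\to\mathbb R$ be positively homogeneous of degree one and convex along segments with direction in $\mathcal D$. For each $x_0\in\mathcal K\cap\mathcal D$ there is a linear function $\ell$ with $\ell\le F$ on $\mathcal K$ and $\ell(x_0)=F(x_0)$.
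\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Work in the space of algebraic curvature tensors on $\mathbb R^n$. Let $\mathcal K=\{\Ric>0\}$. Let $\mathcal D$ consist of the Kulkarni--Nomizu products $(\xi\otimes\xi)\wedge A$, with $A$ symmetric. This cone spans. It meets $\mathcal K$, since $(\xi\otimes\xi)\wedge g$ has Ricci tensor $(n-2)\xi\otimes\xi+|\xi|^2g$.

A \emph{splitting} of $R\in\mathcal K$ is a convex combination $R=tR'+(1-t)R''$ with $R',R''\in\mathcal K$ and $R'-R''\in\mathcal D$. Finitely many successive splittings produce a probability measure with barycenter $R$, called a laminate. Let $F(R)$ be the supremum of the mean of $|\cdot|$ over these laminates. Then $F\ge|\cdot|$, and $F$ is homogeneous of degree one and concave along $\mathcal D$.

We claim that $F\equiv\infty$. If $F(R)=\infty$, then $F$ is infinite at every point of $\mathcal K\cap(R+\mathcal D)$. Any two points of $\mathcal K$ are joined by a polygon in $\mathcal K$ with sides in $\mathcal D$. So $F$ is either infinite everywhere or finite everywhere. In the second case, Theorem~\ref{thm:KK} applied to $-F$ gives a linear $\ell\ge F$ on $\mathcal K$. For every Weyl tensor $W$ we would then have $2\ell(R)\ge|R+W|+|R-W|$. This is impossible for $n\ge4$.

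Let $R_0$ be the curvature tensor of the unit sphere, and let $\mathcal L$ be the linearized curvature operator at the flat metric. Fix $\tau\in(0,1)$ and $N$. We claim that there is a symmetric tensor field $h\in C_c^\infty(B^0_1)$ with
\begin{equation}\label{eq:realize}
\tau R_0+\mathcal Lh\in\mathcal K\ \text{ everywhere},\qquad \fint_{B^0_1}|\tau R_0+\mathcal Lh|>N.
\end{equation}

Consider one splitting, with $R'-R''=(\xi\otimes\xi)\wedge A$. For a function $\psi$ of one variable, $\mathcal L(\psi(\xi\cdot x)A)$ is a fixed multiple of $\psi''(\xi\cdot x)(R'-R'')$. Choose $\psi$ smooth and periodic, so that $R+\mathcal L(\psi(\xi\cdot x)A)$ stays in the segment $[R',R'']$ and equals its endpoints on open sets of relative measure close to $t$ and $1-t$. Take $h=\delta^2\chi\,\psi(\xi\cdot x/\delta)A$, where $0\le\chi\le1$ is a cutoff equal to one on most of the ball.

For small $\delta$, the tensor $R+\mathcal Lh$ stays within $O(\delta)$ of the segment, hence in $\mathcal K$. It equals $R'$ and $R''$ on open sets of nearly the correct measures. Fill most of these sets with finitely many disjoint balls, and repeat the construction in them for the next splittings. Since $F(\tau R_0)=\infty$, this proves \eqref{eq:realize}.

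Finally, choose disjoint $\delta$-balls covering a fraction at least $c(n)$ of the round sphere. In normal coordinates on each of them, add $\delta^2h(x/\delta)$ to the round metric. The new metric is $O(\delta)$-close to the round one in $C^1$, and on these balls its curvature is $R_0+(\mathcal Lh)(x/\delta)+O(\delta)$. By \eqref{eq:realize}, for small $\delta$,
\[
\Ric\ge(1-2\tau)(n-1)g,\qquad \int|\Rm|\,dV\ge c(n)N-C(n).
\]
Multiply the metric by $1-2\tau$, and let $\tau\to0$ and $N\to\infty$, choosing $\delta$ small each time.
\end{proof}

\end{document}
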